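\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={5.9in,8.5in}]{geometry}
\usepackage{hyperref}
\renewcommand\labelenumi{(\roman{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\q}{q^*}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\Par}{\mathsf P_*}
\newcommand{\bp}{\mathbf p}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Universal lower bounds for modularity with near-optimal constants}
\author{Claude}
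\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a sparse $n$-vertex graph with degrees $d_v$ and no vertex of nearly linear degree has modularity at least $(0.935\sum_v\sqrt{d_v}-O(n))/\sum_v d_v$. This strengthens a theorem of Agdur, Kam\v{c}ev and Skerman. The constant exceeds the best one previously known even for random graphs, and it cannot be raised above $1.14$.

For partitions into two parts we find the optimal constant, which is the Parisi constant $\Par\approx0.763$. In particular, random regular graphs of large degree asymptotically maximise the bisection width among all sparse regular graphs. This was previously known only among locally treelike graphs. With a smaller constant, we also extend the theorem of Agdur, Kam\v{c}ev and Skerman to the full range $\bar d\le n^{2/3}$ of average degrees and remove its condition on the maximum degree.
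\end{abstract}

\section{Introduction}

Algorithms that look for communities in a network need a way to score a proposed division of its vertices. The usual choice is the \emph{modularity} of Newman and Girvan~\cite{NG}. Let $G=(V,E)$ be a simple graph with $n$ vertices, $m\ge1$ edges, degrees $d_v$, average degree $\bar d$ and maximum degree $\Delta$. A partition $\cA$ of $V$ has score
\[
q_\cA(G)=\sum_{A\in\cA}\left(\frac{e(A)}m-\frac{\vol(A)^2}{4m^2}\right),
\]
where $e(A)$ counts the edges inside $A$ and $\vol(A)=\sum_{v\in A}d_v$. The subtracted sum is called the \emph{degree tax}. We write $\q(G)$ for the largest score of a partition, and $\q_k(G)$ for the largest score of a partition with at most $k$ parts.

A high score indicates structure only if it exceeds what the degrees alone guarantee. Agdur, Kam\v{c}ev and Skerman~\cite{AKS} showed that this guarantee is substantial. Suppose that, for some constants $C>1$ and $\gamma>0$,
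\begin{equation}\label{eq:hyp}
\bar d\ge1\quad\text{and}\quad \vol(L)\ge(1+\gamma)m,\qquad\text{where } L=\{v:d_v<C\bar d\}.
\end{equation}
They proved that $\q(G)\ge(0.26-o(1))\gamma/\sqrt{C\bar d}$ if also $\Delta=o(n)$ and $\bar d=o(n^{1/10})$. Random graphs have modularity of the same order, so they are the least modular graphs up to a constant factor.

We show that this factor is close to $1$, and that for two parts it tends to $1$. The right function of the degrees turns out to be $S(G)=\sum_v\sqrt{d_v}$. To state a bound that holds for all graphs, let $d_v'$ be the number of neighbours of $v$ whose degree is at most $n/\bar d^K$, and put
\[
S_K(G)=\sum_v\sqrt{d'_v}.
\]
Thus $S_K(G)=S(G)$ whenever $\Delta\bar d^K\le n$. Let $\Par\approx0.7632$ be the ground state energy of the Sherrington--Kirkpatrick model, defined in~\eqref{eq:sk} below.

\begin{theorem}\label{t:main}
For every $\eps>0$ there is a constant $K$ such that every graph $G$ satisfies
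\[
\textup{(i)}\quad \q(G)\ge\q_4(G)\ge\frac{0.935\,S_K(G)-Kn}{2m},
\qquad
\textup{(ii)}\quad \q_2(G)\ge\frac{(\Par-\eps)S_K(G)-Kn}{2m}.
\]
\end{theorem}

For example, a $d$-regular graph with $d^{K+1}\le n$ has modularity at least $0.935/\sqrt d-K/d$. Under~\eqref{eq:hyp}, the graph $G[L]$ has at least $\gamma m$ edges. So if $C\bar d^{K+1}\le n$, then $\q(G)\ge0.935\gamma/\sqrt{C\bar d}-K/\bar d$, whatever the maximum degree.

The proof of (ii) also gives the optimal constant in Alon's bisection theorem~\cite{Alon}. A \emph{bisection} is a partition into two parts whose sizes differ by at most one.

\begin{theorem}\label{t:bis}
For every $\eps>0$ there is a constant $K$ such that every $n$-vertex $d$-regular graph with $K\le d\le n^{1/K}$ has a bisection with at most
\[
\left(\frac d4-\frac{\Par-\eps}2\sqrt d\right)n
\]
edges between the parts.
\end{theorem}

To reach $\Par$ in these two theorems we use one result from spin glass theory, proved in a recent preprint of Chen~\cite{Chen} that builds on work of Lopatto~\cite{Lop}. It is stated in Appendix~\ref{app:parisi}. Without it, our proofs give both theorems with $0.7627$ in place of $\Par$. No other result of this paper depends on it.

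Theorem~\ref{t:main} is informative when the degrees are large, but bounded by a small power of $n$. The next theorem improves the bound of~\cite{AKS} in the remaining ranges as well.

\begin{theorem}\label{t:range}
\leavevmode
\begin{enumerate}
\item If~\eqref{eq:hyp} holds, then for every $t\in[0,1]$,
\[
\q_2(G)\ge\frac{t\gamma}{\pi\sqrt{C\bar d}}-\frac{t^2C^2\bar d}{2n}-\frac{\Delta}{n\bar d}.
\]
In particular, $\q(G)\ge(1/\pi-o(1))\gamma/\sqrt{C\bar d}$ if $\bar d=o(n^{2/3})$ and $\Delta=o(n\sqrt{\bar d})$.
\item There is $c=c(C,\gamma)>0$ such that, for large $n$, every graph satisfying~\eqref{eq:hyp} and $\bar d\le n^{2/3}$ has $\q(G)\ge c/\sqrt{\bar d}$.
\item If $\Delta=o(m)$, then $\q_2(G)\ge\frac12\cdot\frac{S(G)}{2m}-o(1)$.
\end{enumerate}
\end{theorem}

\paragraph{Are random graphs the least modular?}
The following upper bounds show how little room remains in Theorem~\ref{t:main}. Given positive weights $w_v$ with sum $W$, the Chung--Lu graph contains each edge $uv$ independently with probability $w_uw_v/W$, which we assume is at most $1$. We write \emph{whp} for `with probability tending to $1$ as $n\to\infty$'.

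\begin{theorem}\label{t:upper}
\leavevmode
\begin{enumerate}
\item For every $\eps>0$ and every sufficiently large fixed $d$, whp
\[
\q(G_{n,d/n})\le\frac{1.14}{\sqrt d}\qquad\text{and}\qquad\q_2(G_{n,d/n})\le\frac{\Par+\eps}{\sqrt d}.
\]
\item Every Chung--Lu graph satisfies $\E[2m\,\q(G)]\le23\sum_v\sqrt{w_v}$.
\end{enumerate}
\end{theorem}

So for two parts the answer is asymptotically yes. For unrestricted partitions we do not find the exact constant, but only place it between $0.935$ and $1.14$. Part (ii) shows that $S(G)/2m$ is the correct order of magnitude for irregular degree sequences too.

\paragraph{Modularity and bisection results}
Using non-rigorous methods from statistical physics, Reichardt and Bornholdt predicted that $G_{n,d/n}$ has modularity about $0.97/\sqrt d$~\cite{RB1}, and that for other degree distributions the modularity scales like $S(G)/2m$~\cite{RB2}. The best rigorous lower bound for binomial and random regular graphs of large degree was $(\Par-o(1))/\sqrt d$. It comes from the theorem of Dembo, Montanari and Sen~\cite{DMS} that their bisection width is $(d/4-\Par\sqrt d/2+o(\sqrt d))n$. The upper bounds had constant $2$ for random regular graphs~\cite{MS18} and about $3$ for binomial ones~\cite{RS}. See~\cite{MS25} for a survey.

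Among deterministic results, the closest to ours is due to El Alaoui, Montanari and Sellke~\cite{EMS23}. They proved the bound of Theorem~\ref{t:bis} for \emph{locally treelike} regular graphs, assuming the property later established in~\cite{Chen}. This improved the constant $2/\pi$ of Lyons~\cite{Lyons}. For regular graphs that may contain short cycles, R\"aty, Sudakov and Tomon~\cite{RST} extended Alon's bound $dn/4-\Omega(n\sqrt d)$ to $d\le n^{2/3}$, and Janzer, Tomon and Yip~\cite{JTY} treat denser graphs. These results concern the order of the second term. For regular graphs, Theorem~\ref{t:range}(ii) already follows from~\cite{RST}, and our proof of Theorem~\ref{t:range}(i) adapts their method.

\paragraph{Tightness of Theorems~\ref{t:bis} and~\ref{t:range}}
Theorem~\ref{t:bis} is tight for random regular graphs, by~\cite{DMS}. The exponent $2/3$ in Theorem~\ref{t:range} cannot be increased, as we explain in Section~\ref{sec:upper}. The constant $\frac12$ in Theorem~\ref{t:range}(iii) is attained by a perfect matching, for which $S(G)=2m$ and $\q_2(G)\le\frac12$.

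\subsection{Application to power-law graphs}

Since our bounds involve only $\sum_v\sqrt{d_v}$ and $\sum_v d_v$, they apply to any limiting degree distribution with a finite mean. This includes every power law with exponent greater than $2$.

\begin{cor}\label{c:power}
There is an absolute constant $K$ with the following property. If the degree of a uniformly random vertex of $G_n$ converges to $Z$ in distribution, and its mean converges to $\E Z\in(0,\infty)$, then
\[
\liminf_{n\to\infty}\q(G_n)\ge\frac{\max\{\frac12\E\sqrt Z,\ 0.935\,\E\sqrt Z-K\}}{\E Z}.
\]
\end{cor}

In Section~\ref{sec:power} we deduce that the preferential attachment graph with $h$ edges per step whp has modularity at least $0.62/\sqrt h$, for large $h$.

\subsection{Key techniques}

\paragraph{Choosing the parts gradually}
Each vertex runs a martingale that decides its part in many small steps. In every round the steps of adjacent vertices are positively correlated, and these correlations add up. This plan comes from algorithms for spin glasses~\cite{Sub,Mon,EMS21,EMS23}. As in Hessian ascent~\cite{Sub,JSS}, each round uses fresh Gaussians with a covariance chosen from the current state. We obtain four parts by splitting off one part at a time. Repeated splitting was used heuristically in~\cite{RB1}.

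\paragraph{Square roots of random walks}
The analysis in~\cite{EMS23} relies on independence between the branches of a tree. In its place we give each vertex the square root of the occupation measure of a short random walk. These are unit vectors in any graph, and they have the required inner products however many short cycles there are (Lemma~\ref{l:walk}). Related vectors were used for a weighted Alon--Boppana bound in~\cite{ST}, and for testing bipartiteness in~\cite{FR}.

\paragraph{Correlated neighbourhoods help}
We also need averages over neighbourhoods to be concentrated. This can fail, for instance when many vertices have the same neighbours. Lemma~\ref{l:conc} shows that any such failure itself produces a bipartition with a high score.

\section{Correlated Gaussians from random walks}

Sums over $uv\in E$ count each edge once. The following lemma is the source of the optimal constant.

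\begin{lemma}\label{l:walk}
Let $Q$ be a stochastic matrix indexed by $V$, let $R\ge2$ be an integer, and put $\mu_v=\frac1R\sum_{j=0}^{R-1}Q^j(v,\cdot)$. Let $(g_o)_{o\in V}$ be independent standard Gaussians. Then the variables
\begin{equation}\label{eq:field}
\xi_v=\sum_{o\in V}\sqrt{\mu_v(o)}\,g_o
\end{equation}
are standard Gaussians. For $u\ne v$, writing $a=Q(v,u)$ and $b=Q(u,v)$, we have
\[
\E\,\xi_u\xi_v\ge\Big(1-\frac1R\Big)\frac{\sqrt a+\sqrt b}{1+\sqrt{ab}}.
\]
\end{lemma}

\begin{proof}
Each $\mu_v$ is a probability measure, so $\xi_v$ has variance $1$. Let $\nu_v=\frac1R\sum_{j=0}^{R-2}Q^j(v,\cdot)$. This measure has mass $1-1/R$, and $\nu_v\le\mu_v$ pointwise. Conditioning on the first step of the walk gives $\mu_v\ge a\nu_u$ and $\mu_u\ge b\nu_v$. Hence
\[
(\sqrt{\mu_v}-\sqrt{a\nu_u})(\sqrt{\mu_u}-\sqrt{b\nu_v})\ge0
\]
at every point of $V$. Expanding this, and using $\nu_u\le\mu_u$ and $\nu_v\le\mu_v$, we get
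\[
(1+\sqrt{ab})\sqrt{\mu_u\mu_v}\ \ge\ \sqrt{a\mu_u\nu_u}+\sqrt{b\mu_v\nu_v}\ \ge\ \sqrt a\,\nu_u+\sqrt b\,\nu_v .
\]
Summing over $V$ proves the lemma.
\end{proof}

The true correlation may be much larger than this bound. The excess does no harm as long as we apply only monotone functions.

\begin{lemma}\label{l:mono}
Let $\xi,\xi'$ be jointly Gaussian standard variables with correlation $\rho\ge\rho_0\ge0$. Let $f,g:\R\to[-1,1]$ be non-decreasing with $\E f(\xi)=\E g(\xi)=0$. Then
\[
\E f(\xi)g(\xi')\ge\rho_0\,\E[\xi f(\xi)]\,\E[\xi g(\xi)]-\rho_0^2 .
\]
\end{lemma}

\begin{proof}
Up to constants, $f$ and $g$ are positive mixtures of indicators of upper half-lines. So by Slepian's inequality the left side is non-decreasing in $\rho$, and we may take $\rho=\rho_0$. It then equals $\sum_{j\ge1}\hat f_j\hat g_j\rho_0^j$, where $\hat f_j,\hat g_j$ are the coefficients in the orthonormal Hermite basis. By Cauchy--Schwarz, the terms with $j\ge2$ sum to at most $\rho_0^2$ in absolute value.
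\end{proof}

To control the degree tax, we keep our walks away from vertices of high degree. Fix two thresholds $D\ge1$ and $\Delta'>0$. If $d_v\le D$, let $N^+(v)$ be the set of neighbours of $v$ with degree at most $\Delta'$. Otherwise let $N^+(v)=\emptyset$. Put $\ell_v=|N^+(v)|$. Let $B_r(v)$ be the set of vertices reachable from $v$ in at most $r$ steps, where a step goes from a vertex $x$ to a member of $N^+(x)$. Finally, set
\[
\tau_r=\Delta+\Delta'(D+1)^{2r}.
\]

\begin{definition}
Random variables $(f_v)_{v\in V}$ are \emph{$r$-local} if there are independent random seeds $(\omega_o)_{o\in V}$ such that each $f_v$ is a function of $(\omega_o)_{o\in B_r(v)}$.
\end{definition}

\begin{lemma}\label{l:tax}
Let $r\ge1$. The sum of $d_ud_v$ over ordered pairs with $B_r(u)\cap B_r(v)\ne\emptyset$ is at most $2m\tau_r$. Consequently, if $(c_v)$ is an $r$-local colouring in which every $c_v$ has law $\bp\in\R^k$, then its partition $\cA$ into colour classes satisfies
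\[
\E[2m\,q_\cA(G)]\ge2\sum_{uv\in E}\big(\Prob(c_u=c_v)-|\bp|^2\big)-\tau_r .
\]
\end{lemma}

\begin{proof}
Let $I(o)=\{v:o\in B_r(v)\}$. If $d_o>\Delta'$, then $I(o)=\{o\}$. Suppose that $d_o\le\Delta'$. Every other vertex of $I(o)$ is joined to $o$ by a path of length at most $r$ on which all vertices except $o$ have degree at most $D$. Thus
\[
\vol(I(o))\le\Delta'+D\Delta'(D+1)^{r-1}\le\Delta'(D+1)^r.
\]
Now fix $u$. The set $B_r(u)$ has at most $(D+1)^r$ members, and only $u$ itself can have degree above $\Delta'$. So $\bigcup_{o\in B_r(u)}I(o)$ has volume at most $\tau_r$, which gives the first claim.

For all other pairs, $c_u$ and $c_v$ are independent and $\Prob(c_u=c_v)=|\bp|^2$. Hence the expected degree tax is at most $|\bp|^2+\tau_r/2m$.
\end{proof}

If a bipartition $\cA$ is encoded by $\sigma\in\{\pm1\}^V$, then
\begin{equation}\label{eq:two}
2m\,q_\cA(G)=\sum_{uv\in E}\sigma_u\sigma_v-\frac1{4m}\Big(\sum_vd_v\sigma_v\Big)^2 .
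\end{equation}
The next lemma is the hyperplane rounding of Goemans and Williamson~\cite{GW}, used as in~\cite{RST}.

\begin{lemma}\label{l:round}
Let $(z_v)_{v\in V}$ be vectors of length at most $1$ with non-negative inner products. Then
\[
2m\,\q_2(G)\ge\frac2\pi\sum_{uv\in E}\ip{z_u}{z_v}-\frac1{4m}\Big(\sum_vd_v^2+\sum_{u\ne v}d_ud_v\ip{z_u}{z_v}\Big).
\]
\end{lemma}

\begin{proof}
Extend each $z_v$ to a unit vector using a new coordinate of its own. Let $\sigma_v$ be the sign of its inner product with a common standard Gaussian vector. For $u\ne v$, the expectation $\E\sigma_u\sigma_v=\frac2\pi\arcsin\ip{z_u}{z_v}$ lies between $\frac2\pi\ip{z_u}{z_v}$ and $\ip{z_u}{z_v}$. Now take expectations in~\eqref{eq:two}.
\end{proof}

We can now show that local functions are concentrated on neighbourhoods unless the modularity is large.

\begin{lemma}\label{l:conc}
Let $(f_v)$ be $r$-local with values in $[0,1]$, and let $Z_v=\sum_{u\in N^+(v)}(f_u-\E f_u)$. Then
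\[
\sum_{v:\,\ell_v>0}\frac{\E|Z_v|}{\sqrt{\ell_v}}\le\sqrt{2\pi n\,\big(2m\,\q_2(G)+\tau_{r+1}\big)} .
\]
\end{lemma}

\begin{proof}
The entrywise square of a covariance matrix is positive semidefinite. So there are vectors $y_u$ with $\ip{y_u}{y_{u'}}=\Cov(f_u,f_{u'})^2\ge0$, and these satisfy $|y_u|\le1$. Put $Y_v=\sum_{u\in N^+(v)}y_u$. By Cauchy--Schwarz,
\begin{equation}\label{eq:var}
\E Z_v^2=\sum_{u,u'\in N^+(v)}\Cov(f_u,f_{u'})\le\ell_v|Y_v| .
\end{equation}
Let $\hat Y_v=Y_v/|Y_v|$, or $\hat Y_v=0$ if $Y_v=0$, and put $z_v=\frac12(y_v+\hat Y_v)$. All inner products among these vectors are non-negative, so
\[
\sum_{uv\in E}\ip{z_u}{z_v}\ge\frac14\sum_v\sum_{u\in N^+(v)}\ip{y_u}{\hat Y_v}=\frac14\sum_v|Y_v| .
\]
Also $\ip{z_u}{z_v}=0$ when $B_{r+1}(u)$ and $B_{r+1}(v)$ are disjoint. Lemmas~\ref{l:tax} and~\ref{l:round} therefore give
\[
\sum_v|Y_v|\le2\pi\big(2m\,\q_2(G)+\tau_{r+1}\big).
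\]
By~\eqref{eq:var}, the sum in the statement is at most $\sum_v|Y_v|^{1/2}\le(n\sum_v|Y_v|)^{1/2}$.
\end{proof}

\section{From correlated Gaussians to modularity bounds}

We begin with Theorem~\ref{t:range}, for which one round of Gaussians is enough. We then iterate to prove Theorems~\ref{t:main} and~\ref{t:bis}.

\subsection{Modularity bounds from a single round}

\begin{proof}[Proof of Theorem~\ref{t:range}]
(i) Put $D=C\bar d$. For $v\in L$ let $k_v$ be the number of neighbours of $v$ in $L$, and for $v\notin L$ let $k_v=0$. Then $\sum_vk_v\ge\vol(L)-\vol(V\setminus L)\ge2\gamma m$. Let $b_v\in\R^V$ be $k_v^{-1/2}$ times the indicator of these $k_v$ neighbours, or zero if $k_v=0$. Writing $e_v$ for the standard basis vectors, set $z_v=(e_v+tb_v)/\sqrt2$. Then $|z_v|\le1$ and
\[
\sum_{uv\in E}\ip{z_u}{z_v}\ge\frac t2\sum_v\sqrt{k_v}\ge\frac{t\gamma m}{\sqrt D}.
\]
Each coordinate of $\sum_vd_vb_v$ is a sum of at most $D$ non-zero terms. By Cauchy--Schwarz, $|\sum_vd_vb_v|^2\le D\sum_{v\in L}d_v^2\le2mD^2$. Therefore
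\[
\sum_vd_v^2+\Big|\sum_vd_vz_v\Big|^2\le2\sum_vd_v^2+t^2\Big|\sum_vd_vb_v\Big|^2\le4m\Delta+2t^2mD^2 .
\]
The claim follows from Lemma~\ref{l:round} and $2m=n\bar d$.

(ii) Apply (i) with $t=\gamma/(\pi C^{5/2})$. Since $\bar d/n\le\bar d^{-1/2}$ and $\Delta\le n$,
\[
\q(G)\ge\frac{\gamma^2}{2\pi^2C^3\sqrt{\bar d}}-\frac1{\bar d}.
\]
This suffices if $\bar d$ exceeds some $d_0(C,\gamma)$, so assume that $\bar d\le d_0$. The graph $G[L]$ has at least $\gamma m$ edges and all its degrees are below $D$. It therefore has a matching of size $s=\lfloor\gamma m/2D^2\rfloor$, whose vertices have total volume $w\le2sD$. Make each matching edge a part, and put the remaining vertices in one further part. At most $w-2s$ edges join different parts, so the score is at least
\[
1-\frac{w-2s}m-\Big(1-\frac w{2m}\Big)^2-\frac{sD^2}{m^2}\ \ge\ \frac sm\Big(2-\frac{(s+1)D^2}m\Big).
\]
For large $n$ this is at least $s/m\ge\gamma/(4C^2d_0^2)$.

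(iii) Fix large constants $D$ and $R$, and take $\Delta'=\Delta$. From a vertex $v$ with $1\le d_v\le D$, let $Q$ move to a uniformly random neighbour. At all other vertices let $Q(v,v)=1$. Colour $v$ by the sign of the variable $\xi_v$ in~\eqref{eq:field}. This colouring is $R$-local.

For an edge $uv$, put $s_{uv}=\frac12(\sqrt{Q(v,u)}+\sqrt{Q(u,v)})\le1$. Lemma~\ref{l:walk} gives $\E\xi_u\xi_v\ge(1-1/R)\,2s_{uv}/(1+s_{uv}^2)$. For $s,z\in[0,1]$ we have
\[
\arcsin\frac{2s}{1+s^2}=2\arctan s\ge\frac{\pi s}2,\qquad\arcsin\big((1-\tfrac1R)z\big)\ge(1-\eta)\arcsin z,
\]
where $\eta=\arccos(1-1/R)$. Hence $2\Prob(c_u=c_v)-1\ge(1-\eta)s_{uv}$. Moreover,
\[
\sum_{uv\in E}s_{uv}=\frac12\sum_{d_v\le D}\sqrt{d_v}\ge\frac{S(G)}2-\frac m{\sqrt D}.
\]
Apply Lemma~\ref{l:tax}, noting that $\tau_R=o(m)$, and then let $D$ and $R$ tend to infinity.
\end{proof}

\subsection{Modularity bounds from many rounds}

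We first describe what a single vertex does. The description makes no reference to the graph.

\begin{definition}
Let $\xi^1,\dots,\xi^T$ be independent standard Gaussians. A \emph{$k$-part scheme} consists of a probability vector $\bp\in\R^k$, vectors $\theta_1,\dots,\theta_T\in\R^k$ and measurable functions $h_t:\R^t\to[-1,1]$ such that
\begin{enumerate}
\item for every $x\in\R^{t-1}$, the function $h_t(x,\cdot)$ is non-decreasing and $\E h_t(x,\xi^t)=0$;
\item $M=\bp+\sum_{t=1}^Th_t(\xi^1,\dots,\xi^t)\,\theta_t$ is almost surely a probability vector.
\end{enumerate}
Let $s_t(x)=\E[\xi^th_t(x,\xi^t)]\in[0,1]$, and regard $s_t=s_t(\xi^1,\dots,\xi^{t-1})$ as a random variable. The \emph{value} of the scheme is
\[
\val=2\sum_{t=1}^T|\theta_t|^2\,\E[s_t]\,\sqrt{\E[s_t^2]} .
\]
\end{definition}

\begin{lemma}\label{l:schemes}
\leavevmode
\begin{enumerate}
\item There is a $4$-part scheme of value greater than $0.9354$, and a $2$-part scheme with $\bp=(\frac12,\frac12)$ of value greater than $0.7627$.
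\item For every $\eps>0$ there is a $2$-part scheme with $\bp=(\frac12,\frac12)$ of value at least $\Par-\eps$.
\end{enumerate}
\end{lemma}

This lemma is a computation with one-dimensional processes, and we give it in the appendices. The next proposition shows that the value of a scheme can be realised on any sparse graph.

\begin{prop}\label{p:main}
For every scheme there is a constant $C_0$ such that the following holds. Let $R\ge2$ and $r=TR$, and suppose that $G$, $D$ and $\Delta'$ satisfy $\tau_{r+1}\le2n$. Then there is an $r$-local colouring, in which every colour $c_v$ has law $\bp$, whose partition $\cA$ satisfies
\[
\E[2m\,q_\cA(G)]\ge\Big(1-\frac1R\Big)\val\sum_v\sqrt{\ell_v}-C_0\Big(n+\sqrt{2mn\,\q_2(G)}\Big).
\]
\end{prop}

\begin{proof}
The seed at a vertex $o$ consists of standard Gaussians $g_o^1,\dots,g_o^T$ and a uniform variable $U_o\in[0,1]$, all independent. Let $\mathcal F_t$ be generated by all the Gaussians with superscript at most $t$.

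\medskip\noindent\emph{The construction.}
Suppose that $\xi_v^1,\dots,\xi_v^{t-1}$ have been defined for all $v$ and are $\mathcal F_{t-1}$-measurable. Suppressing $t$ from the notation, put
\[
s_v=s_t(\xi_v^1,\dots,\xi_v^{t-1}),\qquad W_v=\sum_{u\in N^+(v)}s_u^2 .
\]
If $W_v>0$, let $Q(v,u)=s_u^2/W_v$ for $u\in N^+(v)$. If $W_v=0$, let $Q(v,v)=1$. All other entries of $Q$ are zero. Define $\xi_v^t$ by~\eqref{eq:field}, using this matrix and the Gaussians $g_o^t$.

Given $\mathcal F_{t-1}$, the variables $\xi_v^t$ are jointly Gaussian and standard. So for each fixed $v$, the sequence $\xi_v^1,\dots,\xi_v^T$ consists of independent standard Gaussians. Put
\[
h_v^t=h_t(\xi_v^1,\dots,\xi_v^t),\qquad M_v=\bp+\sum_th_v^t\theta_t,
\]
and use $U_v$ to sample $c_v$ from the probability vector $M_v$. Then $c_v$ has law $\bp$.

The measure $\mu_v$ in round $t$ is supported on $B_R(v)$ and is determined by the numbers $s_u$ with $u\in B_R(v)$. By induction $(\xi_v^t)_v$ is $tR$-local, so the colouring is $r$-local. Since $\E[h_v^t\mid\mathcal F_{t-1}]=0$, for $u\ne v$ we have
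\begin{equation}\label{eq:orth}
\Prob(c_u=c_v)=\E\ip{M_u}{M_v}=|\bp|^2+\sum_t|\theta_t|^2\,\E[h_u^th_v^t].
\end{equation}

\medskip\noindent\emph{The gain in one round.}
Fix $t$ and condition on $\mathcal F_{t-1}$. For an edge $uv$, let $a=Q(v,u)$ and $b=Q(u,v)$, and let $\rho_0$ be the lower bound in Lemma~\ref{l:walk}. Then $\rho_0^2\le2(a+b)$. Also $(\sqrt a+\sqrt b)\sqrt{ab}\le a+b$, so $\rho_0\ge(1-1/R)(\sqrt a+\sqrt b)-(a+b)$. Lemma~\ref{l:mono} now gives
\[
\E[h_u^th_v^t\mid\mathcal F_{t-1}]\ge\Big(1-\frac1R\Big)s_us_v(\sqrt a+\sqrt b)-3(a+b).
\]
We sum this over the edges. The terms $a+b$ add up to at most $n$ because $Q$ is stochastic. Our choice of $Q$ gives $\sum_{u:\,uv\in E}s_u\sqrt{Q(v,u)}=\sqrt{W_v}$. Hence
\begin{equation}\label{eq:round}
\sum_{uv\in E}\E[h_u^th_v^t]\ge\Big(1-\frac1R\Big)\sum_v\E\big[s_v\sqrt{W_v}\big]-3n .
\end{equation}

\medskip\noindent\emph{Replacing $W_v$ by its mean.}
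Let $\beta=(\E s_t^2)^{1/2}$, and suppose that $\beta>0$. Every $s_u$ has the same law as $s_t$, so $\E W_v=\beta^2\ell_v$. For $\ell_v>0$ we have
\[
\big|\sqrt{W_v}-\beta\sqrt{\ell_v}\big|\le\frac{|W_v-\E W_v|}{\beta\sqrt{\ell_v}} .
\]
Apply Lemma~\ref{l:conc} with $f_u=s_u^2$. Since $0\le s_v\le1$, we obtain
\begin{equation}\label{eq:mean}
\sum_v\E\big[s_v\sqrt{W_v}\big]\ge\beta\,\E[s_t]\sum_v\sqrt{\ell_v}-\frac1\beta\sqrt{2\pi n\,\big(2m\,\q_2(G)+2n\big)} .
\end{equation}
If $\beta=0$, this holds trivially without the last term. The numbers $T$, $|\theta_t|$ and $\beta$ depend only on the scheme. Substituting~\eqref{eq:orth}, \eqref{eq:round} and~\eqref{eq:mean} into Lemma~\ref{l:tax} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix a $k$-part scheme and an integer $R\ge2$, and let $K\ge6(TR+1)$. We may assume that $\bar d\ge2$, since otherwise $S_K(G)\le2n$ and the claimed bounds are negative. Take $D=\bar d^2$ and $\Delta'=n/\bar d^K$. Then $D+1\le\bar d^3$, so $\tau_{TR+1}\le2n$. Moreover,
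\[
\sum_v\sqrt{\ell_v}\ge S_K(G)-\sum_{d_v>D}\sqrt{d_v}\ge S_K(G)-\frac{2m}{\sqrt D}=S_K(G)-n .
\]
Put $F=2m\,\q_k(G)$, so that $F\ge2m\,\q_2(G)$. Proposition~\ref{p:main} gives
\[
F\ge\Big(1-\frac1R\Big)\val\cdot(S_K(G)-n)-C_0n-C_0\sqrt{nF}.
\]
As $C_0\sqrt{nF}\le F/R+RC_0^2n$, it follows that
\[
F\ge\frac{R-1}{R+1}\val\cdot S_K(G)-C_1n,
\]
where $C_1$ depends only on the scheme and on $R$. Use the schemes of Lemma~\ref{l:schemes}, take $R$ large, and then take $K$ large enough that also $K\ge C_1$.
\end{proof}

\subsection{Bisections of regular graphs}

\begin{proof}[Proof of Theorem~\ref{t:bis}]
Let $f(x)=\sum_{uv\in E}x_ux_v+\frac12|x|^2$, and let $b$ be the maximum of $f(\sigma)$ over all $\sigma\in\{\pm1\}^V$ that encode bisections. The best bisection has $(m-b+n/2)/2$ edges between its parts. So it suffices to prove that $b\ge(\Par-\eps/2)n\sqrt d$. We may assume that $b\le n\sqrt d$, as $\Par<1$.

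Suppose that $x\in[-1,1]^V$ has sum zero. The function $f$ is convex in every direction $e_u-e_v$. So, without changing the sum or decreasing $f$, we can move to a point with at most one coordinate outside $\{\pm1\}$. Such a coordinate must equal zero, and by convexity we can round it without decreasing $f$. Hence $0\le b$ and $\sum_{uv\in E}x_ux_v\le f(x)\le b$.

Now let $\sigma$ encode any bipartition $\cA$, and let $\alpha$ be the mean of its entries. Taking $x_v=(\sigma_v-\alpha)/(1+|\alpha|)$ and using~\eqref{eq:two}, we get
\begin{equation}\label{eq:bal}
2m\,q_\cA(G)=\sum_{uv\in E}(\sigma_u-\alpha)(\sigma_v-\alpha)\le(1+|\alpha|)^2b .
\end{equation}
In particular, $2m\,\q_2(G)\le4n\sqrt d$.

Take the scheme of Lemma~\ref{l:schemes}(ii) with value at least $\Par-\eps/8$, a large $R$, and $D=\Delta'=d$. For large $K$ we have $\tau_{TR+1}\le2n$. The colouring from Proposition~\ref{p:main} satisfies $\E\alpha^2\le\tau_{TR}/2m\le2/d$, by the first claim of Lemma~\ref{l:tax}. Taking expectations in~\eqref{eq:bal} gives
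\[
\big(1+\sqrt{2/d}\big)^2b\ge(\Par-\eps/4)n\sqrt d-3C_0nd^{1/4}.
\]
This is enough when $d$ is large.
\end{proof}

\section{Lower bounds for power-law graphs}\label{sec:power}

\begin{proof}[Proof of Corollary~\ref{c:power}]
Convergence in distribution together with convergence of the means implies that the degrees are uniformly integrable. So $\Delta=o(n)$, and the vertices of degree above $n/\bar d^K$ have volume $o(n)$. This gives $S(G_n)-S_K(G_n)\le\sum_v(d_v-d_v')=o(n)$. Since $S(G_n)/n\to\E\sqrt Z$ and $2m/n\to\E Z$, the two bounds follow from Theorems~\ref{t:range}(iii) and~\ref{t:main}(i).
\end{proof}

Consider the classical preferential attachment graph with $h$ edges per step, with loops and repeated edges deleted. Whp only $o(n)$ edges are deleted~\cite[Section 4.1]{AKS}. By~\cite{BRST}, the degree distribution converges in probability to the law given by
\[
\Prob(Z\ge j)=\frac{h(h+1)}{j(j+1)}\qquad(j\ge h).
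\]
Here $\E Z=2h$, which is also the limit of the average degree, and $\E\sqrt Z=(\frac43+o(1))\sqrt h$ as $h\to\infty$. As $0.935\cdot\frac23>0.62$, the modularity is whp at least $0.62/\sqrt h$ for every large fixed $h$.

\section{Upper bounds on modularity}\label{sec:upper}

We use two general facts. The first is the inequality $\q(G)\le\frac k{k-1}\q_k(G)$ of Dinh and Thai~\cite{DT}. The second is that, for any $A\subseteq V$ and $\alpha\in\R$, the vector $x$ with $x_v=\mathbf 1_{v\in A}-\alpha$ satisfies
\begin{equation}\label{eq:centre}
e(A)-\frac{\vol(A)^2}{4m}\le e(A)-\alpha\vol(A)+\alpha^2m=\sum_{uv\in E}x_ux_v .
\end{equation}

These facts explain the exponent in Theorem~\ref{t:range}. Choose $\alpha\in[0,1]$ so that $x$ is orthogonal to a non-negative leading eigenvector of the adjacency matrix. If the second eigenvalue $\lambda_2$ is non-negative, the right side of~\eqref{eq:centre} is at most $\lambda_2n/2$, and so $\q(G)\le4\lambda_2/\bar d$. For $n^{2/3}\le d\le n^{3/4}$ there are graphs with all degrees $(1+o(1))d$ and $\lambda_2=O(n/d)$~\cite[Section 1]{RST}. They satisfy~\eqref{eq:hyp} and have modularity $O(n/d^2)$, which is $o(d^{-1/2})$ once $d/n^{2/3}\to\infty$.

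Let $J$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent centred Gaussians, with variance $2$ on the diagonal and $1$ elsewhere. The Parisi constant is
\begin{equation}\label{eq:sk}
\Par=\lim_{n\to\infty}\frac1{2n^{3/2}}\,\E\max_{\sigma\in\{\pm1\}^n}\sigma^{\mathsf T}J\sigma .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Note that $G_{n,d/n}$ is the Chung--Lu graph with all weights equal to $d$. Let $a_{uv}$ be the indicator of the edge $uv$, and let $p_{uv}=w_uw_v/W$. In~\eqref{eq:centre} take $\alpha=\sum_{v\in A}w_v/W$. Then $\sum_vw_vx_v=0$, so $\sum_{u<v}p_{uv}x_ux_v\le0$. Hence
\begin{equation}\label{eq:Y}
m\,q_\cA(G)\le\sum_{A\in\cA}Y_A,\qquad\text{where }Y_A=\sum_{u<v}(a_{uv}-p_{uv})x_ux_v .
\end{equation}

\medskip\noindent\emph{Part (i), any number of parts.}
Here $\alpha=|A|/n$, and $Y_A$ has variance at most $\frac12dn\alpha^2(1-\alpha)^2$. Let $H$ be the binary entropy function with natural logarithms. Apply Bernstein's inequality with failure probability $n^{-2}e^{-nH(\alpha)}$ and take a union bound. We find that whp every set $A$ satisfies
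\[
Y_A\le\alpha(1-\alpha)\sqrt{H(\alpha)}\,n\sqrt d+n .
\]
The tangent to $H$ at $1/5$ gives $H(\alpha)\le\ln5-(1-\alpha)\ln4$. Therefore
\[
(1-\alpha)^2H(\alpha)\le\max_{y\ge0}y^2(\ln5-y\ln4)=\frac{4(\ln5)^3}{27(\ln4)^2}<0.567^2 .
\]
So whp $m\,\q_k(G)\le0.567n\sqrt d+kn$. Since whp $m=(1+o(1))dn/2$, taking $k=1000$ proves the first bound.

\medskip\noindent\emph{Part (i), two parts.}
We follow the Gaussian comparison of~\cite{DMS}. Let $\Pi$ be the orthogonal projection onto the vectors with sum zero, and let $p=d/n$. By~\eqref{eq:Y},
\[
2m\,\q_2(G)\le X:=\max_{\sigma\in\{\pm1\}^n}\sum_{u<v}(a_{uv}-p)(\Pi\sigma)_u(\Pi\sigma)_v .
\]
Replace the maximum by $\lambda^{-1}\ln\sum_\sigma\exp(\lambda\,\cdot)$, which changes it by at most $n/\lambda$. The resulting function has third derivative $O(\lambda^2)$ in each variable $a_{uv}$. So replacing the variables $a_{uv}-p$ one at a time by $\sqrt{p(1-p)}J_{uv}$ changes its expectation by $O(\lambda^2dn)$ in total. Take $\lambda=d^{-1/3}$. By Jensen's inequality, adding the diagonal terms of $J$ does not decrease the expected maximum. Thus
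\[
\E X\le\tfrac12\sqrt p\;\E\max_\sigma\sigma^{\mathsf T}\Pi J\Pi\sigma+O(nd^{1/3}).
\]
The map $J\mapsto\Pi J\Pi$ is an orthogonal projection on the space of symmetric matrices, where the law of $J$ is isotropic. Hence $\E[J\mid\Pi J\Pi]=\Pi J\Pi$, and by Jensen's inequality we may replace $\Pi J\Pi$ by $J$. This gives $\E X\le(\Par\sqrt d+O(d^{1/3})+o(1))n$. The Efron--Stein inequality shows that $X$ has variance $O(dn)$, and the second bound follows.

\medskip\noindent\emph{Part (ii).}
From $\q(G)\le2\q_2(G)$, \eqref{eq:Y} and bilinearity,
\[
2m\,\q(G)\le8\max_{x,y\in\{\pm1\}^n}\sum_{u<v}(a_{uv}-p_{uv})x_uy_v .
\]
By symmetrisation with Gaussian multipliers, the expected maximum is at most
\[
2\sqrt{\pi/2}\;\E\max_{x,y}\sum_{u<v}J_{uv}a_{uv}x_uy_v .
\]
Condition on $G$, and let $d_v^+$ and $d_v^-$ count the neighbours of $v$ that are larger and smaller than $v$. For signs we have $(x_uy_v-x_u'y_v')^2\le(x_u-x_u')^2+(y_v-y_v')^2$. So the Sudakov--Fernique inequality bounds the conditional expectation of the last maximum by
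\[
\sqrt{2/\pi}\sum_v\Big(\sqrt{d_v^+}+\sqrt{d_v^-}\Big)\le\sqrt{2/\pi}\cdot\sqrt2\,S(G).
\]
Finally, $\E S(G)\le\sum_v\sqrt{w_v}$ and $16\sqrt2<23$.
\end{proof}

\section{Concluding remarks}

Among sparse graphs of large degree, random graphs are asymptotically the hardest to split into two communities. We have not decided whether the same is true when any number of parts is allowed. If it is, the prediction of~\cite{RB1} suggests that $0.935$ can be replaced by about $0.97$.

Proposition~\ref{p:main} turns any better scheme into a better bound. However, our schemes move all vertices along one common direction $\theta_t$ in each round. This is what makes the extra correlations caused by short cycles harmless, and we do not know how to move in several directions at once. It would also be interesting to find the best constants when $\bar d=n^\alpha$ for a fixed $\alpha<2/3$. We have made no attempt to estimate the constant $K$.

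\appendix
\section{Proof of Lemma~\ref{l:schemes}(i)}

\paragraph{One split}
Let $B$ be a standard Brownian motion, and let $\xi^j=\sqrt T(B_{j/T}-B_{(j-1)/T})$ for $1\le j\le T$. Given $p\in(0,1)$, choose $a$ with $\Prob(B_1>a)=p$, and let $F$ be the indicator of $B_1>a$. Define
\[
h_j=\E[F\mid\xi^1,\dots,\xi^j]-\E[F\mid\xi^1,\dots,\xi^{j-1}].
\]
These functions take values in $[-1,1]$, are non-decreasing and centred in their last variable, and sum to $F-p$.

Write $\varphi$ for the standard normal density. Gaussian integration by parts gives $s_j=T^{-1/2}u_{(j-1)/T}$, where
\[
u_t=\frac1{\sqrt{1-t}}\,\varphi\Big(\frac{a-B_t}{\sqrt{1-t}}\Big)
\]
is the conditional density of $B_1$ at $a$ given $B_t$. Thus $\E u_t=\varphi(a)$. Similarly, $\E u_t^2$ is the density at $(a,a)$ of two standard Gaussians with correlation $t$, which is $e^{-a^2/(1+t)}/(2\pi\sqrt{1-t^2})$. As $T\to\infty$, the sums $\sum_j\E[s_j]\sqrt{\E[s_j^2]}$ are Riemann sums of an increasing integrable function, and they converge to
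\[
g(p)=\frac1{2\pi}\int_0^1(1-t^2)^{-1/4}\exp\Big(-\frac{a^2}2\Big(1+\frac1{1+t}\Big)\Big)\,dt .
\]
Let
\[
I=\int_0^1(1-t^2)^{-1/4}\,dt=\frac{\sqrt\pi\,\Gamma(3/4)}{2\,\Gamma(5/4)}=1.1981\ldots
\]
The function $(1-t^2)^{-1/4}(1+\frac1{1+t})$ is the derivative of $-2(1-t)^{3/4}(1+t)^{-1/4}$, so its integral over $[0,1]$ is $2$. Jensen's inequality therefore gives
\[
g(p)\ge\frac I{2\pi}\,e^{-a^2/I}.
\]
For $p=\frac14,\frac13,\frac12$ we have $0\le a<0.6745$, $0\le a<0.4308$ and $a=0$ respectively. Hence
\[
g(\tfrac14)>0.1304,\qquad g(\tfrac13)>0.1633,\qquad g(\tfrac12)>0.1906 .
\]
Taking $p=\frac12$, $\bp=(\frac12,\frac12)$ and all $\theta_j=(1,-1)$ gives $2$-part schemes whose values tend to $4g(\frac12)=2I/\pi>0.7627$.

\paragraph{Four parts}
Let $\bp_i\in\R^4$ be the uniform distribution on $\{i,\dots,4\}$, and take $\bp=\bp_1$. We run three stages of $T$ rounds each. Stage $i$ is the split above with $p_i=1/(5-i)$, with outcome $F_i$ and direction $\theta^{(i)}=e_i-\bp_{i+1}$. Its increments are multiplied by the indicator that $F_j=0$ for all $j<i$. This indicator depends only on earlier stages, and it has mean $(5-i)/4$. Since
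\[
\bp_i+(F_i-p_i)\theta^{(i)}=F_ie_i+(1-F_i)\bp_{i+1},
\]
the final vector $M$ is one of $e_1,\dots,e_4$. So this is a $4$-part scheme. We have $|\theta^{(i)}|^2=1+1/(4-i)$, and the indicator multiplies each term $\E[s_j]\sqrt{\E[s_j^2]}$ by $((5-i)/4)^{3/2}$. As $T\to\infty$ the value therefore tends to
\[
\frac83\,g(\tfrac14)+3\Big(\frac34\Big)^{3/2}g(\tfrac13)+\sqrt2\,g(\tfrac12)>0.34773+0.31819+0.26954>0.9354 .\tag*{\qed}
\]

\section{The Parisi scheme}\label{app:parisi}

Here we prove Lemma~\ref{l:schemes}(ii), using the diffusion on which the algorithms of~\cite{Mon,EMS21,EMS23} are based. For a non-decreasing, right-continuous, integrable function $\zeta:[0,1)\to[0,\infty)$, let $\Phi$ solve
\[
\Phi_t+\tfrac12\big(\Phi_{xx}+\zeta(t)\Phi_x^2\big)=0,\qquad\Phi(1,x)=|x| .
\]
By~\cite{AC}, $\Par$ is the minimum over $\zeta$ of $\Phi(0,0)-\frac12\int_0^1t\zeta(t)\,dt$. Fix the minimiser, and let
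\[
dX_t=\zeta(t)\Phi_x(t,X_t)\,dt+dB_t,\qquad X_0=0 .
\]
We use the following facts.
\begin{enumerate}
\item The function $\Phi(t,\cdot)$ is even, convex and $1$-Lipschitz, and tends uniformly to $|\cdot|$ as $t\to1$. For $t_*<1$, its derivatives in $x$ of every positive order are bounded and continuous on $[0,t_*]\times\R$. These standard facts are collected in~\cite[Section 3.1]{Chen}.
\item $\E\,\Phi_x(t,X_t)^2=t$ for every $t$ in the support of the measure $d\zeta$~\cite[Proposition 3]{CHL}.
\item The function $\zeta$ is smooth, and the support of $d\zeta$ is all of $[0,1)$~\cite[Theorem 1.3]{Chen}. For the statement about the support, see also~\cite{OAI}.
\end{enumerate}

Put $N_t=\Phi_x(t,X_t)$ and $u_t=\Phi_{xx}(t,X_t)\ge0$. It\^o's formula gives $N_t=\int_0^tu_s\,dB_s$. By (ii) and (iii), $\E N_t^2=t$, and hence $\E u_t^2=1$, for all $t<1$. Applying It\^o's formula to $\Phi(t,X_t)$ and to $N_tX_t$ gives
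\[
\E[\Phi(t,X_t)-N_tX_t]=\Phi(0,0)-\frac12\int_0^ts\zeta(s)\,ds-\int_0^t\E u_s\,ds .
\]
The left side tends to zero as $t\to1$, because $N_tX_t=|N_t||X_t|$ and $|N_t|\to1$ in $L^2$. So $\int_0^1\E u_t\,dt=\Par$. Choose $t_*<1$ with $\int_0^{t_*}\E u_t\,dt>\Par-\eps$.

Let $\delta=t_*/T$ and $t_j=j\delta$. Let $\psi_j(x,\cdot)$ be the non-decreasing function that maps a standard Gaussian to the law of $X_{t_j}$ given $X_{t_{j-1}}=x$. Define $Y_0=0$ and $Y_j=\psi_j(Y_{j-1},\xi^j)$, so that $(Y_j)$ has the same law as $(X_{t_j})$. Take $\bp=(\frac12,\frac12)$, all $\theta_j=(1,-1)$, and
\[
h_j=\tfrac12\big(\Phi_x(t_j,Y_j)-\Phi_x(t_{j-1},Y_{j-1})\big).
\]
This is a $2$-part scheme, since $\Phi_x$ is non-decreasing in $x$ with values in $[-1,1]$, and $N$ is a martingale.

Among all couplings of two given laws on $\R$, the monotone coupling maximises the expected product. So on the event $Y_{j-1}=x$,
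\[
s_j\ge\frac1{2\sqrt\delta}\,\E\big[N_{t_j}(B_{t_j}-B_{t_{j-1}})\mid X_{t_{j-1}}=x\big]=\frac{\sqrt\delta}2\,\bar u_j(x),
\]
where $\bar u_j(x)=\delta^{-1}\,\E\big[\int_{t_{j-1}}^{t_j}u_t\,dt\mid X_{t_{j-1}}=x\big]\ge0$. The value of the scheme is therefore at least
\[
\sum_{j=1}^T\delta\,\E\big[\bar u_j(X_{t_{j-1}})\big]\sqrt{\E\big[\bar u_j(X_{t_{j-1}})^2\big]} .
\]
The map $t\mapsto u_t$ is uniformly continuous from $[0,t_*]$ to $L^2$. Hence, as $T\to\infty$, this sum tends to $\int_0^{t_*}\E u_t\,(\E u_t^2)^{1/2}\,dt>\Par-\eps$. \qed

\end{document}
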